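\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\srk}{\mathrm{srk}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Splitting rank in variable curvature]{On splitting rank of nonpositively curved manifolds and bounded cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed Riemannian $n$-manifold of nonpositive sectional curvature. We define splitting ranks $\srk^k$ in terms of the curvature tensor, and show that the comparison map $H^*_b(M,\R)\to H^*(M,\R)$ is surjective in all degrees $*\geq \max_k(\srk^k+k)$. This range is sharp. If $\max_k(\srk^k+k)\leq n$ at a single point, then $M$ has positive simplicial volume. In particular, Gromov's conjecture on manifolds with nonpositive sectional curvature and negative Ricci curvature holds for Einstein metrics in every dimension. In place of barycentric straightening we use a Schwarz lemma for Jacobians, obtained by solving an elliptic system.
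\end{abstract}

\maketitle

\section{Introduction}

A real singular cochain on a space $M$ is called bounded if its values on singular simplices form a bounded set. Such cochains compute the bounded cohomology $H^*_b(M,\R)$, and forgetting the bound gives the comparison map
$$\eta':H^*_b(M,\R)\longrightarrow H^*(M,\R).$$
Dually, real homology carries the $\ell^1$-seminorm $\|\cdot\|_1$. For a closed oriented connected manifold, the seminorm of the fundamental class is the simplicial volume $\|M\|$. It is positive exactly when $\eta'$ is onto in the top degree \cite{Gr}.

In negative curvature, geodesic simplices of dimension at least two have bounded volume, so $\eta'$ is onto in degrees $\geq 2$ \cite{Gr}, \cite{IY}. Once zero curvature is allowed, products with a circle give classes that are not bounded. It is expected that local Euclidean factors are the only obstruction in the top degree (see \cite[p.~11]{Gr} and \cite[Conjecture 1.1]{CW2}).

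\begin{conj}[Gromov]\label{conj}
A closed manifold with nonpositive sectional curvature and negative Ricci curvature has positive simplicial volume.
\end{conj}

For locally symmetric spaces this is due to Lafont and Schmidt \cite{LS}, building on Connell and Farb \cite{CF}, and to Bucher-Karlsson \cite{Bu}. Lafont and Wang \cite{LW} went below the top degree. Wang \cite{W} then proved surjectivity in degrees $\geq\srk(X)+2$, apart from five excluded factors. Here the splitting rank $\srk(X)$ is the largest dimension of a totally geodesic product $Y\times\R$ in the symmetric space $X$.

Much less is known in variable curvature. Conjecture \ref{conj} holds in dimension three by Connell and Wang \cite{CW2}, and in dimension four by the work of Connell, Ruan and Wang \cite{CRW} and of Kim and Wan \cite{KW}. In all dimensions, Connell and Wang \cite{CW1}, \cite{CW2} proved positivity when, at some point, all geodesic rays have rank one or all Jacobi operators have nullity at most $n/4$. A global hypothesis of the second kind also gives surjectivity in lower degrees \cite{CW1}. These hypotheses exclude all products and all symmetric spaces of higher rank. An analogue of the conjecture for convex projective manifolds is treated by Tamburelli \cite{Ta}.

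We extend the theory of the splitting rank to arbitrary metrics of nonpositive curvature. Say that two tangent vectors $v,v'$ \emph{commute} if $\la R(v,v')v',v\ra=0$. Let $\srk^k(y)$ be the largest dimension of the centralizer of a $k$-dimensional abelian subspace of $T_yM$ (see Definition \ref{def:srk}), and put
$$s(y)=\max_{k\geq 1}\big(\srk^k(y)+k\big),\qquad s(M)=\max_{y\in M}s(y).$$

\begin{main}
Let $M$ be a closed connected Riemannian manifold of dimension $n\geq 2$ with nonpositive sectional curvature.
\begin{enumerate}
\item The comparison map $\eta':H^*_b(M,\R)\to H^*(M,\R)$ is surjective in all degrees $*\geq s(M)$.
\item If $M$ is oriented and $s(y)\leq n$ for at least one point $y\in M$, then $\|M\|>0$.
\end{enumerate}
\end{main}

\begin{cor}\label{cor:main}
Let $(M,h)$ be as above and oriented. Then $\|M\|>0$ in each of the following cases.
\begin{enumerate}
\item $M$ is Einstein and not flat. If $\Ric=-h$, then in fact $\|M\|\geq c_n\vol(M)$, where $c_n>0$ depends only on $n$.
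\item At some point, the eigenvalues $r_1\leq\dots\leq r_n$ of $-\Ric$ satisfy $r_n<\frac{n+1}{n-1}\,r_1$.
\item At some point, every Jacobi operator $R(\cdot,v)v$ with $v\neq0$ has nullity at most $n/2$.
\end{enumerate}
\end{cor}

\begin{remark}
In negative curvature $s(M)=2$. If $M$ is covered by a symmetric space $X$ of non-compact type, then $s(M)=\srk(X)+1$ by Proposition \ref{prop:s}. So the Main Theorem contains the negatively curved case and the theorems of \cite{LS}, \cite{Bu}, \cite{LW} and \cite{W} quoted above. It also reaches the degree $\srk(X)+1$ left open in \cite{W}, with no excluded factors.
\end{remark}

{\bf Example of a product:} Let $M=M_1\times M_2$, where the $M_i$ are closed oriented hyperbolic manifolds with $2\leq\dim M_1\leq \dim M_2=d$ and $b_1(M_1)>0$. Then $s(M)=d+2$. In degree $d+1$ there is a nonzero homology class of the form $[S^1\times M_2]$, whose seminorm is zero. Hence $\eta'$ is not onto in degree $s(M)-1$.

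\begin{remark}
We do not prove Conjecture \ref{conj} in full. Our theorem says that if $\|M\|=0$, then \emph{every} tangent space contains an abelian subspace $V\neq0$ whose centralizer has codimension less than $\dim V$. A counterexample would have to be degenerate in this way at all of its points.
\end{remark}

\begin{remark}
We do not straighten simplices. By a theorem of Gaifullin \cite{Ga}, a cycle can be replaced by a map $f$ from a manifold of bounded curvature whose volume is controlled by the $\ell^1$-norm. We deform $f$ until its Jacobian is bounded pointwise (Theorem \ref{thm:schwarz}). To do so, we add to the harmonic map equation a term that acts only where the Jacobian is too large. As in \cite{CF}, \cite{LW} and \cite{W}, the splitting ranks enter through a marriage problem. There each flat direction needs two partners, and here one is enough. The Liouville theorem needed for regularity is proved in the appendix.
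\end{remark}

\section{Splitting rank}

Throughout, $(M,h)$ is closed, connected, of dimension $n\geq2$ and nonpositively curved. We use the convention $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, and set
$$q(v,v')=-\la R(v,v')v',v\ra\geq 0 .$$
In Section \ref{sec:ab} we estimate $s(y)$, and in Section \ref{sec:dom} we convert a bound on $s(y)$ into an inequality for Jacobians.

\subsection{Abelian subspaces}\label{sec:ab}
The function $q$ is symmetric, and it is a positive semidefinite quadratic form in each variable. So the vectors commuting with $v$ form a linear subspace $Z(v)$, namely the kernel of $R(\cdot,v)v$. It follows that if two sets of vectors commute with each other, then so do their spans.

\begin{defn}\label{def:srk}
The centralizer of a subspace $V\subset T_yM$ is $Z(V)=\bigcap_{v\in V}Z(v)$, and $V$ is abelian if $V\subset Z(V)$. The $k$-th splitting rank $\srk^k(y)$ is the maximum of $\dim Z(V)$ over all abelian subspaces $V\subset T_yM$ of dimension $k$. It is defined for those $k\geq1$ for which such a subspace exists.
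\end{defn}

\begin{prop}\label{prop:s}
Let $y\in M$.
\begin{enumerate}
\item If $\dim Z(v)\leq d$ for all nonzero $v\in T_yM$, then $s(y)\leq 2d$.
\item If the eigenvalues of $-\Ric$ at $y$ satisfy $r_n<\frac{n+1}{n-1}r_1$, then $s(y)\leq n$.
\item If $M$ is covered by a symmetric space $X$ of non-compact type, then $s(y)=\srk(X)+1$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) follows from $V\subset Z(V)\subset Z(v)$ for $v\in V$.

For (2), let $V$ be abelian of dimension $k$. Choose orthonormal bases $v_1,\dots,v_k$ of $V$ and $z_1,\dots,z_c$ of $Z(V)^\perp$. Then
$$0<kr_1\leq-\sum_i\Ric(v_i,v_i)=\sum_{i,j}q(v_i,z_j)\leq-\sum_j\Ric(z_j,z_j)\leq c\,r_n .$$
Suppose $c<k$. Since $k+c\leq n$, we have $1\leq c\leq (n-1)/2$, and therefore $r_n/r_1\geq 1+1/c\geq\frac{n+1}{n-1}$, a contradiction. Hence $c\geq k$, that is, $\dim Z(V)+k\leq n$.

For (3), identify $T_yM$ with $\mathfrak p$ by a Cartan decomposition. Then $q(v,v')=0$ if and only if $[v,v']=0$. By \cite[Proposition 2.10]{W}, our $\srk^k(y)$ is the $k$-th splitting rank of $X$. These numbers decrease strictly with $k$ by \cite[Proposition 2.11]{W}, so the maximum defining $s(y)$ is attained at $k=1$.
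\end{proof}

\subsection{Forms dominated by curvature}\label{sec:dom}
Let $2\leq m\leq n$, and let $A$ be a linear map from an oriented Euclidean $m$-space to $T_yM$. There are a positive orthonormal basis $e_i$, orthonormal vectors $v_i$ and singular values $\lambda_i\geq0$ with $Ae_i=\lambda_iv_i$. We write
$$S=(A^*A)^{1/2},\qquad u=\tr S=\sum\lambda_i,\qquad J=\det S=\prod\lambda_i .$$
Then $A=OS$, where $O$ is the isometric embedding $e_i\mapsto v_i$. The function $u(A)$ is the maximum of $\la P,A\ra$ over all isometric embeddings $P$, so it is convex. On the open set of injective maps, $O$ is unique and smooth in $A$, and it is the gradient of $u$. Thus its derivative $DO$ is symmetric and positive semidefinite. For injective $A$ we define
$$\kappa(A)=-\sum_{i,j}\la R(Ae_i,Ae_j)Oe_j,Oe_i\ra=\sum_{i,j}q(v_i,v_j)\lambda_i\lambda_j .$$
For an $m$-form $\omega$ we put $\omega(A)=\omega(Ae_1,\dots,Ae_m)=\omega(O)J$.

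\begin{defn}
A smooth $m$-form $\omega$ on $M$ is dominated by curvature if $|\omega(A)|\leq\kappa(A)^{m/2}$ for every $y\in M$ and every injective $A:\R^m\to T_yM$.
\end{defn}

Consider the continuous function
$$p_m(y)=\min_{v_1,\dots,v_m}\ \max_{\sigma}\ \prod_{i=1}^m q(v_i,v_{\sigma(i)}),$$
where $(v_i)$ runs over the orthonormal $m$-frames at $y$ and $\sigma$ over the permutations of $\{1,\dots,m\}$.

\begin{lem}\label{lem:match}
We have $\kappa\geq m\,p_m(y)^{1/m}J^{2/m}$, and $p_m(y)>0$ whenever $m\geq s(y)$. If $\Ric=-h$ and $m=n$, then $\kappa\geq nJ^{2/n}$.
\end{lem}

\begin{proof}
Write $q_{ij}=q(v_i,v_j)$. For every $\sigma$ we have $\kappa\geq\sum_iq_{i\sigma(i)}\lambda_i\lambda_{\sigma(i)}$, and the arithmetic--geometric mean inequality gives the first claim.

Suppose that, for some frame, all products $\prod_iq_{i\sigma(i)}$ vanish. By Hall's marriage theorem there are index sets $I,I'$ with $|I|+|I'|=m+1$ and $q_{ij}=0$ on $I\times I'$. Then $k=|I\cap I'|\geq1$. The span $V$ of $\{v_i:i\in I\cap I'\}$ commutes with $v_j$ for every $j\in I\cup I'$. So $V$ is abelian and $\dim Z(V)\geq m+1-k$, which gives $s(y)>m$.

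In the Einstein case $(q_{ij})$ is doubly stochastic, so $\kappa/n\geq\prod_{i,j}(\lambda_i\lambda_j)^{q_{ij}/n}=J^{2/n}$.
\end{proof}

\section{A Schwarz lemma}

This section proves the result that takes the place of the Jacobian estimate for straightened simplices.

\begin{thm}\label{thm:schwarz}
Let $\omega$ be an $m$-form on $M$ dominated by curvature, and let $N$ be a closed oriented Riemannian $m$-manifold with $\Scal_N\geq-1$. For every $\epsilon>0$, every continuous map $N\to M$ is homotopic to a smooth map $f$ with $\omega(df)\leq1+2\epsilon$ everywhere.
\end{thm}

We may assume that $N$ is connected. For a section $B$ of $T^*N\otimes f^*TM$ we write $B_i=B(e_i)$ and $\dv B=\sum\nabla_iB_i$, where indices denote components of covariant derivatives in an orthonormal frame. We put $\Delta=\sum\nabla_i\nabla_i$, and apply the notation of Section \ref{sec:dom} to $A=df$.

\subsection{The isometric part of the differential}
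Let $f:N\to M$ be any smooth map, and let $\Omega\subset N$ be the open set where $A=df$ is injective. On $\Omega$ we put $Y=\dv O$.

\begin{lem}\label{lem:key}
On $\Omega$ we have
\begin{equation}\label{eq:key}
2\la O,\nabla Y\ra\leq-\kappa(A)-\Scal_N ,
\end{equation}
and, for every smooth function $w$,
\begin{equation}\label{eq:prod}
\la O,\nabla\dv(wO)\ra=\Delta w+w\la O,\nabla Y\ra .
\end{equation}
\end{lem}

\begin{proof}
Differentiating $\la O_i,O_j\ra=\delta_{ij}$ gives $\sum_i\la O_i,\nabla_iO_j\ra=-\la Y,O_j\ra$. Hence
$$\la O,\nabla(O\nabla w)\ra=\Delta w-\la Y,O\nabla w\ra,\qquad \la O,\nabla(wY)\ra=\la O\nabla w,Y\ra+w\la O,\nabla Y\ra .$$
Their sum is \eqref{eq:prod}.

Now apply $\nabla_i\nabla_j$ to $\la O_i,O_j\ra=\delta_{ij}$ and sum. With $Q=\sum_{i,j}\la\nabla_iO_j,\nabla_jO_i\ra$ we get
$$0=\sum_{i,j}\la\nabla_i\nabla_jO_i,O_j\ra+\la O,\nabla Y\ra+Q+|Y|^2 .$$
Since $\nabla_i\nabla_jO_i=\nabla_j\nabla_iO_i+R(A_i,A_j)O_i-O(R^N(e_i,e_j)e_i)$, this becomes
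$$2\la O,\nabla Y\ra+\kappa(A)+\Scal_N+Q+|Y|^2=0 .$$
It remains to prove $Q\geq0$. We work at one point, in a frame that diagonalizes $S$, and use the symmetry $\nabla_iA_j=\nabla_jA_i$.

The component of $\nabla_iO_j$ normal to the image of $A$ is $(\nabla_iA_j)^\perp/\lambda_j$. So the normal components contribute $\sum|(\nabla_iA_j)^\perp|^2/(\lambda_i\lambda_j)\geq0$ to $Q$.

The tangential components contribute $\sum a_{ijk}a_{jik}$, where $a_{ijk}=\la\nabla_iO_j,O_k\ra=-a_{ikj}$. The terms with $i=j$ are squares, and those with $k\in\{i,j\}$ vanish. Take three distinct indices, say $1,2,3$, and put $x=a_{123}$, $y=a_{231}$, $z=a_{312}$. They contribute $-2(xy+yz+zx)$. The expression
$$\la\nabla_iA_j,O_k\ra=\lambda_ja_{ijk}+\nabla_iS_{jk}$$
is symmetric in $i,j$, and its last term is symmetric in $j,k$. Alternating over the three indices therefore gives
$$\lambda_1(y+z)+\lambda_2(z+x)+\lambda_3(x+y)=0 .$$
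Since the $\lambda_i$ are positive, two of the three brackets have nonpositive product, say $(x+y)(x+z)\leq0$. Then $xy+yz+zx\leq-x^2\leq0$. Thus $Q\geq0$.
\end{proof}

\begin{remark}
The identity in this proof is a form of the classical expression for scalar curvature in an orthonormal frame. For the frame given by a polar decomposition, a similar identity appears as a scalar constraint in massive gravity \cite{DMZ}. What we need from it is the sign of $Q$.
\end{remark}

\subsection{The equation and its gradient estimate}
By \cite{ES}, the given homotopy class contains a harmonic map $f_0$. We look for $f$ in the form $f=\exp_{f_0}\mathsf s$, where $\mathsf s$ is a section of $f_0^*TM$. Let
$$\xi=\frac{d}{dr}\Big|_{r=1}\exp_{f_0}(r\mathsf s),$$
a section of $f^*TM$. If $df(e)=\lambda v$ with $\lambda\geq0$ and $|v|=1$, then
\begin{equation}\label{eq:xi}
\la v,\nabla_e\xi\ra\geq\lambda-|df_0(e)| .
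\end{equation}
Indeed, $\nabla_e\xi=W_0'(1)+W_1'(1)$, where $W_0$ and $W_1$ are the Jacobi fields on $[0,1]$ with boundary values $(df_0(e),0)$ and $(0,\lambda v)$. The norm of a Jacobi field is convex, so $|W_0'(1)|\leq|df_0(e)|$ and $\la v,W_1'(1)\ra\geq\lambda$.

Fix the constants
$$b=1+\max\|\Ric_N\|,\qquad L=\sqrt m\,\max|df_0|,\qquad\gamma=(1+\epsilon)^{2/m}-1,$$
and $C_0=bL\max(1,2/\gamma)$. Then choose a smooth nondecreasing function $\psi:\R\to[0,\infty)$ with
$$\psi=0\ \text{ on }(-\infty,1+\epsilon],\qquad\psi(1+2\epsilon)>C_0 .$$
For $t\in[0,1]$ we consider the system
\begin{equation}\label{eq:E}
\dv(A+wO)=b\,\xi,\qquad A=df,\quad w=t\,\psi(\omega(A)).
\end{equation}
The function $w$ vanishes near every non-injective $A$. So $wO$, extended by zero, is a smooth function of $A$. The point of the next estimate is that it does not depend on how fast $\psi$ grows.

\begin{prop}\label{prop:grad}
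Every smooth solution of \eqref{eq:E} satisfies $u+w\leq C_0$.
\end{prop}

\begin{proof}
We use the Weitzenb\"ock formula
$$\Delta A_i=\nabla_i\dv A+A(\Ric_Ne_i)-\sum_kR(A_i,A_k)A_k .$$
Pair it with $O_i=v_i$ and sum. The last term gives $\sum\lambda_i\lambda_k^2q(v_i,v_k)\geq0$, so
\begin{equation}\label{eq:W}
\la O,\Delta A\ra\geq\la O,\nabla\dv A\ra+\tr(S\,\Ric_N).
\end{equation}
By \eqref{eq:xi} and the choice of $b$,
\begin{equation}\label{eq:low}
b\la O,\nabla\xi\ra+\tr(S\,\Ric_N)\geq u-bL .
\end{equation}
Both inequalities hold at every point, for any choice of the $v_i$.

On $\Omega$ we have $\Delta u=\la\nabla O,\nabla A\ra+\la O,\Delta A\ra$. Insert $\dv A=b\xi-\dv(wO)$ in \eqref{eq:W} and apply Lemma \ref{lem:key}. This gives
\begin{equation}\label{eq:sub}
\Delta(u+w)\geq\la\nabla O,\nabla A\ra+\frac w2\big(\kappa+\Scal_N\big)+b\la O,\nabla\xi\ra+\tr(S\,\Ric_N).
\end{equation}
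The first term on the right is nonnegative because $DO\geq0$. Where $w>0$ we have $\kappa^{m/2}\geq\omega(A)>1+\epsilon$, so $\kappa+\Scal_N\geq\gamma$. Hence
$$\Delta(u+w)\geq\gamma w/2+u-bL\quad\text{on }\Omega .$$

Let $x_0$ be a maximum point of $u+w$. If $x_0\in\Omega$, then $\gamma w/2+u\leq bL$ at $x_0$, and we are done.

If $x_0\notin\Omega$, then $w=0$ near $x_0$. Choose $O$ at $x_0$ and extend it to a field $P$ of isometric embeddings by parallel transport along radial geodesics. Then $\nabla P=0$ and $\Delta P=0$ at $x_0$. Also $\la P,A\ra\leq u$, with equality at $x_0$, so $\la P,A\ra$ has a local maximum there. By \eqref{eq:W} and \eqref{eq:low}, we get $0\geq\la O,\Delta A\ra\geq u-bL$ at $x_0$.
\end{proof}

\subsection{Existence of a solution}
The system \eqref{eq:E} need not be variational or strongly elliptic, but its symbol is invertible.

\begin{lem}\label{lem:ell}
Let $\Phi(A)=A+w(A)O(A)$. For every $A$ and every unit vector $\zeta$, the symbol
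$$\sigma:a\longmapsto\big(D\Phi(A)(a\otimes\zeta)\big)\zeta,\qquad\text{where }(a\otimes\zeta)e=\la\zeta,e\ra a,$$
has determinant at least $1$.
\end{lem}

\begin{proof}
We may assume that $A$ is injective, since otherwise $\sigma$ is the identity. Then $\sigma a=a+wHa+\ell(a)O\zeta$, where $Ha=(DO(a\otimes\zeta))\zeta$ and $\ell(a)=Dw(a\otimes\zeta)$. The operator $H$ is symmetric and positive semidefinite. From $A+r\,O\zeta\otimes\zeta=O(S+r\,\zeta\otimes\zeta)$ we read off
$$HO\zeta=0,\qquad\ell(O\zeta)=t\,\psi'(\omega(A))\,\omega(A)\la S^{-1}\zeta,\zeta\ra\geq0 .$$
So $\sigma$ acts on the line $\R O\zeta$ by a scalar $\geq1$, and on the quotient by $I+wH$.
\end{proof}

The Schauder estimates for elliptic systems \cite{DN} therefore apply, uniformly as long as $A$ stays bounded. In particular, $C^{2,\alpha}$ solutions of \eqref{eq:E} are smooth. We fix $\alpha\in(0,1)$.

\begin{prop}\label{prop:cpt}
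The set of solutions $(t,\mathsf s)$ of \eqref{eq:E} is compact in $[0,1]\times C^{2,\alpha}(f_0^*TM)$.
\end{prop}

\begin{proof}
Proposition \ref{prop:grad} bounds $df$ and $w$. Pairing \eqref{eq:E} with $\xi$ and using \eqref{eq:xi}, we get
$$b\int_N|\xi|^2=-\int_N\la A+wO,\nabla\xi\ra\leq C_0L\,\vol(N).$$
The function $|\xi|=|\mathsf s|$ is the distance between lifts of $f$ and $f_0$ to the universal cover, so it is uniformly Lipschitz. Hence it is uniformly bounded. Since $M$ has no conjugate points, $\mathsf s$ is bounded in $C^1$.

Suppose there are solutions $(t_j,f_j)$ for which $\mu_j=\max|\nabla df_j|$ tends to infinity, the maximum being attained at $x_j$. In normal coordinates centered at $x_j$ and $f_j(x_j)$, put $\varphi_j(z)=\mu_jf_j(z/\mu_j)$. On compact sets we have $|d\varphi_j|\leq C_0+o(1)$ and $|D^2\varphi_j|\leq1+o(1)$, while $|D^2\varphi_j(0)|=1$.

The rescaled equation is an elliptic system for $\varphi_j$. On compact sets its leading coefficients are uniformly Lipschitz, and its lower order terms are $O(1/\mu_j)$ in the Lipschitz norm. By the interior Schauder estimates, a subsequence converges in $C^2_{loc}$ to a smooth map $\varphi:\R^m\to\R^n$. This map has bounded differential $A$, and
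$$\dv\big(A+t\,\psi(\omega_0(A))O\big)=0,\qquad|D^2\varphi(0)|=1,$$
for some $t\in[0,1]$ and some constant form $\omega_0$. By Theorem \ref{thm:liou} in the appendix, $\varphi$ is affine, a contradiction.

So the solutions are bounded in $C^2$. By the Schauder estimates they are bounded in every $C^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:schwarz}]
Transporting $\dv(A+wO)-b\xi$ back along the geodesics $\exp_{f_0}(r\mathsf s)$ defines a smooth map
$$\mathcal E:[0,1]\times C^{2,\alpha}(f_0^*TM)\longrightarrow C^\alpha(f_0^*TM).$$
We have $\mathcal E(0,0)=0$ because $f_0$ is harmonic. There is no other zero with $t=0$. Indeed, the Dirichlet energy of $\exp_{f_0}(r\mathsf s)$ is convex in $r$ and has derivative zero at $r=0$, while for a solution its derivative at $r=1$ is $-b\int|\xi|^2$.

The partial derivative $D_{\mathsf s}\mathcal E(0,0)$ is
$$\mathsf s\longmapsto\Delta\mathsf s+\sum_iR(\mathsf s,df_0e_i)df_0e_i-b\,\mathsf s .$$
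It is self-adjoint and negative definite, hence invertible. By Lemma \ref{lem:ell}, $D_{\mathsf s}\mathcal E$ is Fredholm everywhere, and by continuity its index is zero.

We now use Smale's mod $2$ degree argument \cite{Sm}. Suppose that $\mathcal E$ has no zero with $t=1$. Fredholm maps are locally proper, so the compact set $\mathcal E^{-1}(0)$ has a closed neighborhood $\mathcal N\subset\{t<1\}$ on which $\mathcal E$ is proper. For small $z$, the set $\mathcal E^{-1}(z)\cap\mathcal N$ misses the frontier of $\mathcal N$. It meets $\{t=0\}$ in exactly one point, where $D_{\mathsf s}\mathcal E$ is invertible. By the Sard--Smale theorem we can take $z$ to be a regular value of $\mathcal E|_{\mathcal N}$. We obtain a compact $1$-manifold with exactly one boundary point, which is impossible.

Thus \eqref{eq:E} has a smooth solution $f$ for $t=1$. By Proposition \ref{prop:grad},
$$\psi(\omega(df))\leq C_0<\psi(1+2\epsilon).$$
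Since $\psi$ is nondecreasing, $\omega(df)<1+2\epsilon$.
\end{proof}

\begin{remark}
The constant in Theorem \ref{thm:schwarz} is optimal. If $M$ is oriented and $\Ric=-h$, then $n^{n/2}d\vol_M$ is dominated by curvature, by Lemma \ref{lem:match}. After rescaling, the theorem gives $\vol(N)\geq|\deg f|\,\vol(M)$ whenever $\Scal_N\geq-n$, with equality for the identity map. For hyperbolic $M$, this is the volume comparison proposed by Schoen \cite{Sc}.
\end{remark}

\section{Application to Bounded Cohomology}

\begin{thm}\label{thm:bdd}
For each $m\geq2$ there is a constant $C_m$, depending only on $m$, with the following property. If $\omega$ is a closed $m$-form on $M$ dominated by curvature, then $[\omega]$ is represented by a singular cocycle of sup norm at most $C_m$.
\end{thm}

\begin{proof}
\textbf{Step 1}: We recall Gaifullin's theorem (see \cite{Ga}, in particular the comparison with the $\ell^1$-seminorm in Section 6). For each $m$ there are a closed oriented smooth $m$-manifold $N_0$ and a constant $a_m$ such that the following holds. For every path-connected space $M$, every $z\in H_m(M,\mathbb Z)$ and every $\epsilon'>0$, there are a possibly disconnected $d$-sheeted covering $N\to N_0$, an integer $l\geq1$ and a continuous map $f:N\to M$ with
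$$f_*[N]=lz,\qquad d/l\leq a_m\|z\|_1+\epsilon' .$$
Fix a metric on $N_0$ with scalar curvature at least $-1$, and put $C_m=a_m\vol(N_0)$.

\textbf{Step 2}: Give $N$ the lifted metric. Since $\omega$ is closed, $\int_Nf^*\omega$ depends only on the homotopy class of $f$. Letting $\epsilon\to0$ in Theorem \ref{thm:schwarz} gives
$$l\,\la[\omega],z\ra\leq\vol(N)=d\,\vol(N_0).$$
Now let $\epsilon'\to0$, and apply the same argument to $-z$. We obtain $|\la[\omega],z\ra|\leq C_m\|z\|_1$. This extends to rational classes by homogeneity. It extends to real classes by continuity, since $H_m(M,\R)$ is finite dimensional.

\textbf{Step 3}: Evaluation of $[\omega]$ is thus a functional of norm at most $C_m$ on the space of real singular $m$-cycles with the $\ell^1$-norm. Extend it to all $m$-chains by the Hahn--Banach theorem. The extension vanishes on boundaries, so it is a bounded cocycle, and it represents $[\omega]$.
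\end{proof}

\begin{proof}[Proof of the Main Theorem]
(1) Let $s(M)\leq m\leq n$; note that $s(M)\geq2$. By Lemma \ref{lem:match}, the continuous function $p_m$ is positive on the compact manifold $M$. Hence every smooth $m$-form has a positive multiple that is dominated by curvature. Theorem \ref{thm:bdd} shows that every class of degree $m$ is bounded.

(2) Let $\rho$ be a smooth function with $0\leq\rho\leq n^{n/2}\sqrt{p_n}$. By Lemma \ref{lem:match}, the closed form $\rho\,d\vol_M$ is dominated by curvature, so $\int_M\rho\leq C_n\|M\|$. Taking the supremum over $\rho$ gives
$$\|M\|\geq\frac{n^{n/2}}{C_n}\int_M\sqrt{p_n}\;d\vol_M .$$
The integrand is continuous and nonnegative, and it is positive at any point $y$ with $s(y)\leq n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
A nonpositively curved Einstein metric that is not flat can be rescaled so that $\Ric=-h$. Then $n^{n/2}d\vol_M$ is dominated by curvature, and Theorem \ref{thm:bdd} gives (1) with $c_n=n^{n/2}/C_n$. Parts (2) and (3) follow from the Main Theorem and Proposition \ref{prop:s}.
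\end{proof}

\begin{remark}
Let $X=G/K$ be a symmetric space of non-compact type, with $G$ the identity component of its isometry group. Surjectivity of $\eta'$ for a torsion-free cocompact lattice implies surjectivity of $H^*_{c,b}(G,\R)\to H^*_c(G,\R)$ in the same degree \cite{LW}. So the latter map is also onto in all degrees $\geq\srk(X)+1$.
\end{remark}

\section{Appendix}

Here we prove the Liouville theorem used in Proposition \ref{prop:cpt}. The scheme is the usual one for elliptic systems \cite{Gi}: a Caccioppoli inequality, decay of the excess, and a bounded subsolution that makes the excess small. The work lies in finding the right convex function of the differential.

\begin{thm}\label{thm:liou}
Let $2\leq m\leq n$. Let $\omega_0$ be a constant $m$-form on $\R^n$, let $\psi$ be smooth, nondecreasing and zero on $(-\infty,1]$, and put $w(A)=\psi(\omega_0(A))$. If $\varphi:\R^m\to\R^n$ is smooth, $A=d\varphi$ is bounded, and $\dv(A+wO)=0$, then $\varphi$ is affine.
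\end{thm}

Fix a closed ball $\mathcal K$ of matrices, centered at $0$, that contains all values of $A$. By a \emph{solution} we mean a smooth solution on $\R^m$ whose differential takes values in $\mathcal K$. The positive constants $c,C$ below depend only on $m,n,\omega_0,\psi$ and $\mathcal K$.

On the support of $w$ the Jacobian $J$ is bounded away from zero. So there is $\delta>0$ such that
$$\mathcal K\cap\operatorname{supp}w\subset\mathcal U:=\{A:\lambda_i>2\delta\text{ for all }i\}.$$
Write $\tau=\dv A$. Near a point where $A\notin\mathcal U$ we have $w=0$ and $\tau=0$. Where $A\in\mathcal U$, the equation and the formula $\omega_0(A)=\omega_0(O)J$ give
\begin{equation}\label{eq:tau}
\tau=-O\nabla w-wY,\qquad\big|\nabla w-\beta\nabla\log J\big|\leq C|\nabla O|,
\end{equation}
with $\beta=\psi'(\omega_0(A))\,\omega_0(A)\geq0$. Since $DO$ is symmetric, positive semidefinite and bounded on $\mathcal K\cap\mathcal U$, we also have there
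\begin{equation}\label{eq:coer}
\la\nabla O,\nabla A\ra\geq c|\nabla O|^2 .
\end{equation}

Choose smooth even functions $\phi_0,\phi_1$ with $\phi_0''\geq0$ and $\phi_1''>0$, such that $\phi_0'(\lambda)=1$ and $\phi_1'(\lambda)=1-\delta/\lambda$ for $\lambda\geq2\delta$. The functions $F_a(A)=\sum_i\phi_a(\lambda_i)$, $a=0,1$, are smooth. They are convex, since the sum of an even convex function over the singular values is convex \cite{Le}. Subtracting a small multiple of $\lambda^2$ from $\phi_1$ on a bounded interval shows that $D^2F_1\geq c$ on $\mathcal K$. For $\theta\in(0,1/2)$ put
$$F=(1-\theta)F_0+\theta F_1,\qquad G=DF(A).$$
On $\mathcal U$ we have $F=u-\theta\delta\log J+\text{const}$ and $G=O-\theta\delta\,OS^{-1}$. Finally, define a smooth vector field $\mathcal X$ on $\R^m$ by
$$\mathcal X_i=\partial_i\big(F(A)\big)-\la G_i,\tau\ra-w\la O_i,Y\ra .$$

\begin{lem}\label{lem:div}
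If $\theta$ is fixed small enough, then every solution satisfies $\dv\mathcal X\geq c|\nabla A|^2$.
\end{lem}

\begin{proof}
Put $\mathcal H=\sum_kD^2F(\partial_kA,\partial_kA)$. Since $\Delta A=\nabla\tau$,
$$\dv\mathcal X=\mathcal H-\la\dv G,\tau\ra-\dv(wO^*Y).$$
Where $A\notin\mathcal U$, this equals $\mathcal H\geq c\theta|\nabla A|^2$. Where $A\in\mathcal U$, we use \eqref{eq:tau} and
$$\dv(wO^*Y)=\la O\nabla w+wY,Y\ra+w\la O,\nabla Y\ra$$
to obtain
$$\dv\mathcal X=\mathcal H-w\la O,\nabla Y\ra-\theta\delta\,\la\dv(OS^{-1}),\,O\nabla w+wY\ra .$$
We have $-w\la O,\nabla Y\ra\geq0$ by \eqref{eq:key}.

The vector $\dv(JOS^{-1})$ is $J$ times the mean curvature vector of the immersion $\varphi$, so it is normal to the image of $O$. Hence $O^*\dv(OS^{-1})=-S^{-1}\nabla\log J$. By \eqref{eq:tau} and $\beta\geq0$,
$$-\la\dv(OS^{-1}),O\nabla w\ra=\la S^{-1}\nabla\log J,\nabla w\ra\geq-C|\nabla A||\nabla O| .$$
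Also $|\la\dv(OS^{-1}),wY\ra|\leq C|\nabla A||\nabla O|$. Using \eqref{eq:coer} to bound $\mathcal H$, we get
$$\dv\mathcal X\geq c|\nabla O|^2+c\theta|\nabla A|^2-C\theta|\nabla A||\nabla O|,$$
with $c,C$ independent of $\theta$. For small $\theta$ this is at least $\frac12c\theta|\nabla A|^2$.
\end{proof}

We fix such a $\theta$. Let $\bar A_r$ be the mean of $A$ over the ball $B_r$ centered at the origin, and define the excess
$$E(r)=\frac1{|B_r|}\int_{B_r}|A-\bar A_r|^2 .$$

\begin{lem}\label{lem:decay}
Every solution satisfies
\begin{equation}\label{eq:cacc}
r^{2-m}\int_{B_{r/2}}|\nabla A|^2\leq CE(r).
\end{equation}
There are $\epsilon_0>0$ and $\vartheta\in(0,1/4)$ such that, for every solution, $E(r)\leq\epsilon_0$ implies $E(\vartheta r)\leq E(r)/2$.
\end{lem}

\begin{proof}
By scaling we may take $r=1$. The field $\mathcal X$ is linear in $\nabla A$, with coefficients that are smooth functions of $A$. Let $\bar{\mathcal X}$ be the field obtained by freezing these coefficients at $\bar A=\bar A_1\in\mathcal K$. With bars denoting values at $\bar A$, it is
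$$\bar{\mathcal X}_i=\la\bar G,\partial_iA\ra-\la\bar G_i,\tau\ra-\bar w\sum_k\partial_k\la\bar O_i,(DO(\bar A)A)_k\ra ,$$
where the last term is omitted if $\bar w=0$. The first two terms together have divergence $\la\bar G,\Delta A-\nabla\tau\ra=0$. Differentiating $O^*O=I$ shows that $\la\bar O_i,(DO(\bar A)A)_k\ra$ is skew in $i,k$, so the last term is also divergence free.

Thus $\dv\bar{\mathcal X}=0$, and clearly $|\mathcal X-\bar{\mathcal X}|\leq C|A-\bar A||\nabla A|$. For a cutoff function $\chi\geq0$ supported in $B_1$, Lemma \ref{lem:div} gives
$$c\int\chi^2|\nabla A|^2\leq\int\chi^2\dv(\mathcal X-\bar{\mathcal X})\leq C\int\chi|\nabla\chi||A-\bar A||\nabla A| .$$
The Cauchy--Schwarz inequality now proves \eqref{eq:cacc}.

Suppose the second assertion fails for a given $\vartheta$ and every $\epsilon_0$. Then there are solutions with differentials $A^j$ such that $0<E^j(1)\to0$ and $E^j(\vartheta)>E^j(1)/2$. By \eqref{eq:cacc}, the fields $(A^j-\bar A^j_1)/\sqrt{E^j(1)}$ are bounded in $H^1(B_{1/2})$. Along a subsequence they converge in $L^2(B_{1/2})$ to a gradient $dg$ with $\|dg\|_{L^2}\leq C$, and $\bar A^j_1\to\bar A\in\mathcal K$.

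Taylor expansion of $\Phi(A)=A+wO$ shows that $\dv(D\Phi(\bar A)dg)=0$. By Lemma \ref{lem:ell} this constant coefficient system is elliptic, uniformly for $\bar A\in\mathcal K$. So $|D^2g|\leq C$ on $B_{1/4}$, and $\lim E^j(\vartheta)/E^j(1)\leq C\vartheta^2$ with $C$ independent of $\vartheta$. For small $\vartheta$ this is a contradiction.
\end{proof}

We need one standard fact about scalar equations. Let $a$ be a bounded, measurable, symmetric matrix field on $\R^m$ with $a\geq I$. Let $g\in H^1_{loc}$ be bounded, with essential infimum $0$ and $\dv(a\nabla g)\leq0$. Then, as $r\to\infty$,
\begin{equation}\label{eq:harn}
r^{-m}\int_{B_r}g^2\to0\qquad\text{and}\qquad r^{1-m}\int_{B_r}|\nabla g|\to0 .
\end{equation}
The first limit follows from the weak Harnack inequality \cite[Theorem 8.18]{GT} and the boundedness of $g$. Testing with $\chi^2/(g+\epsilon)$ gives $\int_{B_r}|\nabla g|^2/(g+\epsilon)^2\leq Cr^{m-2}$ for all $\epsilon>0$. The second limit then follows from the Cauchy--Schwarz inequality.

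\begin{proof}[Proof of Theorem \ref{thm:liou}]
Put $U=u+w$. Inequality \eqref{eq:sub} is local, and here the curvatures and $b$ are zero. With \eqref{eq:coer} it gives $\Delta U\geq c|\nabla O|^2$ where $A\in\mathcal U$. Near any other point, $U=u$ is a convex function of the harmonic field $A$. So $U$ is bounded and subharmonic on $\R^m$.

Consider the rescaled solutions $\varphi(r_jz)/r_j$ with $r_j\to\infty$, and mark their data with a superscript $j$. By \eqref{eq:cacc}, along a subsequence $A^j$ converges to some $A^\infty$ weakly in $H^1_{loc}$, strongly in $L^2_{loc}$ and almost everywhere. By \eqref{eq:harn} applied to $\sup U-U$, the gradients $\nabla U^j$ tend to zero in $L^1_{loc}$. Testing the inequality for $\Delta U^j$ against a cutoff function then gives, for every $r$,
\begin{equation}\label{eq:O}
\int_{B_r\cap\{A^j\in\mathcal U\}}|\nabla O^j|^2\to0 .
\end{equation}

Put $\Xi=F+w$ and $a=I+\beta S^{-1}$. Both are smooth functions of $A$, and $I\leq a\leq CI$ on $\mathcal K$. Where $A\notin\mathcal U$ we have $\mathcal X=\nabla\Xi=a\nabla\Xi$. Where $A\in\mathcal U$, the first formula in \eqref{eq:tau} and the expression for $F$ give
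$$\mathcal X=\nabla\Xi-\theta\delta\,S^{-1}(\nabla w+wO^*Y),\qquad\theta\delta\,\nabla\log J=\nabla U-\nabla\Xi .$$
By the second formula in \eqref{eq:tau}, it follows that on this set
$$|\mathcal X-a\nabla\Xi|\leq C\big(|\nabla U|+|\nabla O|\big).$$
Together with \eqref{eq:O}, this shows that $\mathcal X^j\to a(A^\infty)\nabla\Xi(A^\infty)$ as distributions. By Lemma \ref{lem:div} and weak lower semicontinuity,
$$\dv\big(a(A^\infty)\nabla\Xi(A^\infty)\big)\geq c|\nabla A^\infty|^2 .$$
Apply \eqref{eq:harn} to $g=\operatorname{ess\,sup}\Xi(A^\infty)-\Xi(A^\infty)$. Testing against a cutoff function gives
$$r^{2-m}\int_{B_r}|\nabla A^\infty|^2\leq Cr^{1-m}\int_{B_{2r}}|\nabla g|\to0 .$$
By the Poincar\'e inequality, the excess of $A^\infty$ on some ball $B_{r_*}$ is less than $\epsilon_0$. By strong convergence, the original solution has $E(r_*r_j)<\epsilon_0$ for all large $j$.

Lemma \ref{lem:decay} now gives $E(\vartheta^kr_*r_j)\leq2^{-k}\epsilon_0$ for all $k\geq0$. Fix $r>0$, and for large $j$ choose $k$ with $r\leq\vartheta^kr_*r_j<r/\vartheta$. Then $E(r)\leq\vartheta^{-m}2^{-k}\epsilon_0$, and $k\to\infty$ as $j\to\infty$. Hence $E(r)=0$ for every $r$, so $A$ is constant.
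\end{proof}

\end{document}
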